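\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,dsfont}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\eps{\varepsilon}
\def\1{\mathds 1}
\def\R{\mathbb R}
\def\bZ{\mathbb Z}
\def\bP{\mathbb P}
\def\bE{\mathbb E}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\fb{\mathfrak b}
\def\fh{\mathfrak h}
\def\d{{\rm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\dist}{dist}

\title[One-dimensional bosons in a random potential]{Superfluidity and
quasi-long-range order of one-dimensional bosons in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of a weakly repulsive Bose gas on an arbitrarily long
ring, in any external potential that is small compared with the chemical
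potential. We prove that the one-body density matrix decays no faster than a
small power of the distance, and that the superfluid fraction stays positive in
the thermodynamic limit. Thus repulsion can overcome Anderson localization in one
dimension, and the Lieb--Liniger gas in a random potential has a
superfluid--insulator transition. The proof combines a reconnection of world
lines with a multiscale rounding argument for integer currents.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ bosons move on the ring $\Lambda=\R/L\bZ$ with density $\rho=N/L$. Their
Hamiltonian on $L^2_{\rm sym}(\Lambda^N)$ is
\begin{equation}\label{eq:H}
H(\theta)=\sum_{j=1}^N\Big[\Big(-i\partial_j+\frac\theta L\Big)^2+V(x_j)\Big]
+\frac1\rho\sum_{j<k}w(x_j-x_k).
\end{equation}
Here $V$ is a bounded real function and $\theta\in[-\pi,\pi]$ is a twist of the
boundary condition. The interaction $w$ is an even probability measure on
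$[-1,1]$ with $\widehat w\ge0$. This covers smooth mean-field potentials as well
as $w=\delta$. The operator is defined by its quadratic form on $H^1$, and we
write $E(\theta)$ for its lowest eigenvalue.

The operator $H=H(0)$ has a unique positive normalized ground state $\Psi$, with
energy $E=E(0)$ and one-body density matrix
$$
\gamma(x,y)=N\int_{\Lambda^{N-1}}\Psi(x,X)\Psi(y,X)\,dX .
$$
In the units of \eqref{eq:H} the chemical potential and the healing length are of
order one, and large $\rho$ means weak coupling. Our subject is the thermodynamic
limit $L\to\infty$ at fixed $\rho$. Distances are measured on the ring.

\subsection{Main results}

\begin{theorem}[Quasi-long-range order and superfluidity]\label{thm:1}
There are universal constants $\kappa,\rho_0,L_0,c,C>0$ with the following
property. If $\rho\ge\rho_0$, $L\ge L_0$ and $0\le V\le\kappa$, then
\begin{equation}\label{eq:qlro}
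\gamma(x,y)\ge c\rho\,(1+|x-y|)^{-C/\rho}\qquad\text{for all }x,y\in\Lambda .
\end{equation}
If in addition $L\ge\rho^3$, then
\begin{equation}\label{eq:stiff}
c\,\frac{\rho\theta^2}L\le E(\theta)-E(0)\le\frac{\rho\theta^2}L
\qquad\text{for all }|\theta|\le\pi .
\end{equation}
\end{theorem}

The ratio $L(E(\theta)-E(0))/(\rho\theta^2)$ is the superfluid fraction. Nothing
is assumed about the structure of $V$. It may be random, quasi-periodic, or
periodic and commensurate with the density.

Consider in particular the Lieb--Liniger gas \cite{LL} with pair interaction
$g\delta$ and density $\varrho$, in an external potential $V$. Measuring lengths
in units of $(g\varrho)^{-1/2}$ brings it to the form \eqref{eq:H} with
$\rho=\sqrt{\varrho/g}$. Theorem \ref{thm:1} therefore applies when
\begin{equation}\label{eq:LL}
\sup V-\inf V\le\kappa g\varrho\qquad\text{and}\qquad\varrho\ge\rho_0^2g .
\end{equation}
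For \emph{every} $g>0$ and \emph{every} bounded $V$, these conditions hold at
high enough density. The first one is of the right order, as the next result
shows.

\begin{theorem}[Superfluid--insulator transition]\label{thm:2}
Consider the Lieb--Liniger gas with $V=V_0\sum_i\omega_i\1_{[i,i+1)}$, where
$V_0>6$ and the $\omega_i$ are independent and uniform on $\{0,1\}$. Let
$L\to\infty$ through the integers, with $N/L\to\varrho$.
\begin{enumerate}
\item[(i)] If $g\varrho\le V_0/2-3$, then $L(E(\theta)-E(0))\to0$ almost surely.
\item[(ii)] If $g\varrho>V_0/\kappa$ and $\varrho>\rho_0^2g$, then for every
realization of $V$,
\begin{gather*}
\liminf L(E(\theta)-E(0))\ge c\varrho\theta^2,\\
\liminf\gamma(x,y)\ge
c\varrho\,\big(1+\sqrt{g\varrho}\,|x-y|\big)^{-C\sqrt{g/\varrho}}.
\end{gather*}
\end{enumerate}
\end{theorem}

Thus, at fixed disorder and fixed large density, increasing the repulsion turns
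an insulator into a superfluid. This happens although the one-body operator
$-\partial^2+V$ on the line is Anderson localized at all energies \cite{DSS}.
Part (i) is elementary, and the substance of the theorem is part (ii).

\subsection{Bogoliubov's approximation and disorder}
For $V=0$ and fixed $L$, the limit $\rho\to\infty$ is the mean-field limit, in
which Bogoliubov's theory was justified by Seiringer \cite{Sei}. See \cite{DN}
for slowly growing volumes. For summable $\widehat w$, Nam and Napi\'orkowski
\cite{NN} obtained the two-term expansion
\begin{equation}\label{eq:NN}
\gamma(x,y)=\rho-\frac1L\sum_{p\ne0}\frac{p^2+\widehat w(p)-e_p}{2e_p}
\big(1-\cos p(x-y)\big)+o(1),
\end{equation}
where $e_p=\sqrt{p^4+2p^2\widehat w(p)}$ and the error is measured in trace norm.
In three dimensions, condensation and Bogoliubov's depletion formula in the
thermodynamic limit are the subject of the recent preprints \cite{O1,O2}.

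In one dimension \eqref{eq:NN} cannot be uniform in $L$, because the correction
grows like $\log|x-y|/(2\sqrt2\pi)$. The logarithm is expected to exponentiate to
a power law whose exponent is close to $1/(2\sqrt2\pi\rho)$ \cite{Hal,MC}. The
exponent in \eqref{eq:qlro} therefore has the expected order. Rigorous results on
such Luttinger liquids include Lenard's work on impenetrable bosons \cite{Len}
and the renormalization group analysis of spin chains close to free fermions
\cite{BM}.

Giamarchi and Schulz \cite{GS} predicted that a one-dimensional Bose gas stays
superfluid in weak disorder if its repulsion is not too strong, and is localized
otherwise. See also \cite{FWGF,AKPR}. On the insulating side, Seiringer and
Warzel \cite{SW} proved exponential decay of $\gamma$ and absence of
superfluidity for impenetrable bosons. Condensation and superfluidity in a random
potential were studied in \cite{SYZ,KMSY} in Gross--Pitaevskii limits, where the
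coupling tends to zero as the system grows. To our knowledge, the existence of
the superfluid phase at fixed coupling and density has remained open.

We do not prove an upper bound matching \eqref{eq:qlro}, and we do not identify
the exact exponent or the critical point. Unbounded disorder, such as white
noise, is not covered.

\subsection{Outline of the proof}
A random subset $\mathcal S$ of a countable set is called \emph{$\eps$-sparse} if
$\bP(A\subset\mathcal S)\le\eps^{|A|}$ for every finite $A$. The proof has three
steps.

\medskip\noindent
{\bf Step 1 (World lines).} The ground state defines a stationary process of $N$
world lines. In Lemma \ref{lem:typical} we show that, outside a sparse set, every
space-time box of unit size contains of order $\rho$ slowly moving lines. This is
the only step that uses the smallness of $V$.

\medskip\noindent
{\bf Step 2 (Integer currents).} We cut about $\sqrt\rho$ short pieces out of each
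box and consider all ways of reconnecting the loose ends. In Lemma
\ref{lem:embed} we show that this leads, without approximation, to a model of the
following kind.

On the cylinder $\Lambda\times\R$, with $L$ an integer, call the integer points
\emph{even vertices} and their translates by $(\frac12,\frac12)$ \emph{odd
vertices}. Join vertices that differ by $(\pm\frac12,\pm\frac12)$, orienting each
edge from even to odd. This is a square lattice. We identify its edges and faces
with their centres and call the second coordinate time. Fix an integer
$T\ge100L$, and let $\cE$ be the set of edges with time in $[-T,T]$. A face is
\emph{inner} if its four edges belong to $\cE$.

A \emph{flow} is a real function $k$ on $\cE$, extended by zero. Its net outflow
at a vertex is $\dv k$, and its winding is
$\wind k=L^{-1}\sum_e\epsilon_ek_e$, where $\epsilon_e=\pm\frac12$ is the spatial
component of $e$. For a function $\chi$ on faces, $(\d\chi)_e$ is its value to
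the left of $e$ minus its value to the right. Then $\dv\d\chi=0$. If $\chi$ is
supported on inner faces, then also $\wind\d\chi=0$.

Let $K$ be large. Under the reference law $\bP_0$, the variables $\zeta_e$,
$e\in\cE$, have density
$$
p(s)={\rm const}\cdot\big((s-K)(3K-s)\big)_+^q,\qquad q=400,
$$
the variables $U_f$ on inner faces are uniform on $[0,1)$, and all of them are
independent. Put $U_f=0$ on the other faces, and define
\begin{equation}\label{eq:k}
\xi=\zeta+\d U,\qquad k_e=\lfloor\xi_e\rfloor .
\end{equation}

A \emph{current model} is given by a $\sigma$-finite measure $\nu$ on a space of
\emph{backgrounds} $\fb$. Each background measurably specifies a set of
\emph{frozen} edges in $\cE$, a function $\sigma$ on vertices, and a weight
$$
W_\fb(k)=e^{\langle\vartheta,k\rangle}G(k),
$$
where $\vartheta\in\R^\cE$, and $G\ge0$ depends only on the values of $k$ on
frozen edges. We require that
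\begin{equation}\label{eq:model}
\bP=\nu(d\fb)\,W_\fb(k)\,\1(\dv k=\sigma)\,\bP_0(d\zeta,dU)
\end{equation}
be a probability measure whose $(\zeta,U)$-marginal is $\bP_0$. For vertices
$u\ne v$ put
$$
M(u,v)=\int\nu(d\fb)\,\1(\text{no frozen edge at $u$ or $v$})\,
\bE_0\big[W_\fb(k)\1(\dv k=\sigma+\delta_u-\delta_v)\big].
$$

\medskip\noindent
{\bf Step 3 (Multiscale rounding).} We prove that every such model is in a
Kosterlitz--Thouless phase, provided its frozen set is sparse.

\begin{theorem}[Currents with sparse defects]\label{thm:3}
There are universal constants $\eps_0,c,C>0$ such that the following holds for
every current model with $K,L\ge C$ whose frozen set is $\eps_0$-sparse under
$\bP$.
\begin{enumerate}
\item[(a)] For vertices $u\ne v$ with times in $[-2,2]$,
$$M(u,v)M(v,u)\ge\tfrac14(2+|u-v|)^{-C/K^2}.$$
\item[(b)] If $L\ge K^5$ and $|\theta|\le\pi$, then
$$\bE\,\big|\bE[e^{i\theta\wind k}\,|\,\fb]\big|\le2e^{-c\theta^2K^2T/L}.$$
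\end{enumerate}
\end{theorem}

The idea is to add to $\zeta$ a spread-out real flow from $u$ to $v$, at a cost
of order $K^{-2}\log|u-v|$. Rotating the $U_f$ modulo one then makes the total
change of $\xi$ an integer flow, at no further cost. Near frozen edges the $U_f$
cannot be moved. There we find a substitute uniform variable, namely a collective
coordinate of $\zeta$ in an annulus around the defect.

Power-law lower bounds for planar abelian models go back to Fr\"ohlich and
Spencer \cite{FS}, and our collective coordinates are relatives of their spin
waves. Garban and Sep\'ulveda \cite{GSe} view an integer field as a real field
whose fractional parts are known. Later proofs and extensions to diluted lattices
\cite{vEL,DG} rely on correlation inequalities, which we do not have here. Our
decomposition of a sparse set into islands follows a familiar multiscale scheme
\cite{Gacs}, and the use of two opposite shifts is taken from \cite{Pf}. Cutting
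and reconnecting world lines is the basis of the worm algorithm \cite{BPS}.

\subsection*{Organization of the paper}
Sections \ref{sec:local} and \ref{sec:reconnect} contain Steps 1 and 2. Section
\ref{sec:round} develops the rounding procedure, and Section \ref{sec:thm3}
derives Theorem \ref{thm:3} from it. Theorems \ref{thm:1} and \ref{thm:2} are
proved in Section \ref{sec:final}. Constants are universal unless stated
otherwise, and $c,C$ may change from line to line.

\section{Local estimates for the number of particles}\label{sec:local}

We first simplify the setting. A dilation by the factor $\lceil L\rceil/L$ makes
$L$ an integer. Next we mollify $V$, and we convolve $w$ twice with a smooth,
even, non-negative approximate identity. For fixed $N$ and $L$, the resulting
forms converge in the norm of bounded forms on $H^1$, by the one-dimensional
Sobolev inequality. Hence $E(\theta)$ converges, $\Psi$ converges in $H^1$, and
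$\gamma$ converges uniformly.

It therefore suffices to prove Theorem \ref{thm:1}, with uniform constants, when
$L$ is an integer, $V$ is smooth, and the pair interaction is $\lambda w$ with
$w$ smooth and even,
$$
\tfrac12\le\lambda\rho\le1,\qquad w\ge0,\qquad\widehat w\ge0,\qquad\int w=1,
\qquad\operatorname{supp}w\subset[-2,2].
$$
We assume throughout that $\rho$ and $L$ are large.

\begin{lemma}[Local density]\label{lem:density}
There are $\kappa,R,c,C>0$ such that, for every external potential with
$\|\cV\|_\infty\le2\kappa$, the density $n_\cV$ of the $N$-body ground state
satisfies
$$
\int_z^{z+1}n_\cV\le C\rho,\qquad\int_{z-R}^{z+R}n_\cV\ge c\rho
\qquad\text{for all }z .
$$
\end{lemma}

\begin{proof}
In this proof $\Psi$, $n$ and $E_N$ denote the ground state, its density and its
energy for the potential $\cV$. Put $\mu_N=E_N-E_{N-1}$. The bosonic ground state
also minimizes the energy among functions without symmetry. So the trial state
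$f\otimes\Psi$, with $f$ real and normalized, gives
\begin{equation}\label{eq:add}
\mu_{N+1}\le\int\big(|f'|^2+(\cV+\lambda w*n)f^2\big).
\end{equation}
With one particle fewer and $f$ constant, this yields
\begin{equation}\label{eq:mu}
\mu_N\le L^{-1}\int\cV+\lambda\rho .
\end{equation}
In the other direction we remove a particle, as in \cite{HO}. Let
$h=-\partial_1^2+\lambda\sum_{j\ge2}w(x_1-x_j)$. The Hamiltonian is at least
$E_{N-1}+h+\cV(x_1)$. For a real Lipschitz function $\chi=\chi(x_1)$, the IMS
formula then gives
\begin{equation}\label{eq:remove}
N\langle\chi\Psi,h\chi\Psi\rangle\le\int\big((\mu_N-\cV)\chi^2+|\chi'|^2\big)n .
\end{equation}

We need a lower bound on $h$. Since $\widehat w\ge0$ everywhere and
$\widehat w\ge\frac12$ on $[-\frac12,\frac12]$, Parseval's identity shows that
$\int(1-|x|/\ell)_+w\ge c\ell$ for $0<\ell\le1$. Moreover, for an interval $I'$
and a measure $m\ge0$, the inequality
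$\sup|f|^2\le2\inf|f|^2+2|I'|\int|f'|^2$ on $I'$ implies
$$
\int_{I'}|f'|^2+\int_{I'}|f|^2dm\ge
\frac12\min\Big(\frac{m(I')}{|I'|},\frac1{|I'|^2}\Big)\int_{I'}|f|^2 .
$$
Divide $\Lambda$ into intervals $I$ of length $\ell$, with $1/\ell$ an integer,
and apply this to their concentric triples. If $n_I$ counts the points
$x_2,\dots,x_N$ in $I$, we obtain, with some $c_1\in(0,1)$,
\begin{equation}\label{eq:h}
h\ge c_1\sum_I\min(n_I/\rho,\ell^{-2})\,\1_I(x_1).
\end{equation}
Set $\kappa=c_1/80$.

For the upper bound take $\chi=e^{-|x-z|}$, and fix $\ell$ with
$c_1\ell^{-2}\ge8$. By \eqref{eq:mu}, the right side of \eqref{eq:remove} is at
most $4\int\chi^2n$. By \eqref{eq:h}, the particles that share their interval
with at least $\rho\ell^{-2}$ others contribute at most half of $\int\chi^2n$.
The remaining particles contribute at most
$(\rho\ell^{-2}+1)\sum_I\sup_I\chi^2\le C\rho$. Hence $\int\chi^2n\le C\rho$.

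For the lower bound use \eqref{eq:remove} and \eqref{eq:h} with $N+1$ particles,
$\chi=1$ and $\ell=1$. At least half of the particles lie in intervals containing
$\rho/2$ particles or more. Thus $\mu_{N+1}\ge c_1/5-2\kappa$. For large $R$
there is a normalized $f$ supported in $[z-R+2,z+R-2]$ with $|f|\le1$ and
$\int|f'|^2\le c_1/20$. Now \eqref{eq:add} gives
$\lambda\int_{z-R}^{z+R}n\ge c_1/10$.
\end{proof}

From now on $0\le V\le\kappa$. Let $X(t)$, $t\in\R$, be the stationary reversible
diffusion
$$dX_j=\sqrt2\,dB_j+2\,\partial_j\log\Psi(X)\,dt$$
with invariant density $\Psi^2$. Its components are the \emph{lines}. Take as
reference $N$ independent Brownian paths with generator $\partial^2$, started
from Lebesgue measure. By the Feynman--Kac formula, the law of $X$ on
$[-\beta,\beta]$ has density
\begin{equation}\label{eq:FK}
e^{2\beta E}\,\Psi(X(-\beta))\,\Psi(X(\beta))\,e^{-\cA(X)} .
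\end{equation}
Here, for any finite family $\eta$ of paths,
$$
\cA(\eta)=\sum_{\omega\in\eta}\int V(\omega(t))\,dt
+\lambda\sum_{\{\omega,\omega'\}\subset\eta}\int w(\omega(t)-\omega'(t))\,dt,
$$
and each integral runs over the times at which its integrand is defined.

A Brownian bridge $\omega$ of duration $s\in[1,4]$, whose endpoints are a bounded
distance apart, has at time $t$ a density bounded by $C/\sqrt{t(s-t)}$.
Consequently
\begin{equation}\label{eq:loctime}
\bE\int w(\omega(t)-f(t))\,dt\le C\qquad\text{for every path }f .
\end{equation}
This is why no bound on $\|w\|_\infty$ will be needed.

We attach a \emph{cell} to each vertex $(z,t)$. It is the interval
$[z-\frac12,z+\frac12)$, placed at time $t$ if the vertex is even and at time
$t+\frac32$ if it is odd. Let $e$ be an edge with even endpoint $(z_e,t_e)$. A
path is \emph{of type $e$} if it runs from the cell of the even endpoint to the
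cell of the odd endpoint and stays within distance $2$ of $z_e$. Such a path has
duration $1$ or $2$. It interacts only with paths that meet the box
$$B_e=[z_e-4,z_e+4]\times[t_e,t_e+2].$$
A \emph{piece} is the restriction of a path to an interval with integer endpoints.

We will use three simple facts about sparse sets. The union of two $\eps$-sparse
sets is $2\sqrt\eps$-sparse. If the index set is divided into $m$ classes and the
defining bound holds within each class, then the set is $\eps^{1/m}$-sparse.
Finally, the $D$-neighbourhood of an $\eps$-sparse lattice set is
$(C_D\eps)^{1/C_D}$-sparse, as one sees by considering points more than $2D$
apart. In this section, \emph{sparse} means $\eps$-sparse with $\eps\to0$ as
$\rho\to\infty$, uniformly in $L$, $V$ and $w$.

\begin{lemma}[Typical edges]\label{lem:typical}
There are $c_*,C_*>0$ with the following property. Call $e$ \emph{typical} if at
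most $C_*\rho$ lines meet $B_e$ and the lines contain at least $c_*\rho$ pieces
of type $e$. Then the set of atypical edges is sparse.
\end{lemma}

\begin{proof}
{\bf Fixed times.} Let $\varphi_t$ be Lipschitz functions, indexed by finitely
many integers $t$. Suppose that $Y_t\ge\varphi_t+|\varphi_t'|^2$ and
$\|Y_t\|_\infty\le\kappa$. We claim that
\begin{equation}\label{eq:exp}
\bE\exp\Big(\sum_{t,j}\varphi_t(X_j(t))\Big)
\le\exp\Big(\sum_t\int Y_t\,n_{V-Y_t}\Big).
\end{equation}
We use exponential weights as in \cite{Dav}. Fix $t$, and put
$F=\sum_j\varphi_t(x_j)$ and $u_s=e^{sF}e^{-s(H-E)}u_0$. For $0<s\le1$,
$$
\tfrac12\partial_s\|u_s\|^2=-\langle u_s,(H-E-F-s^2|\nabla F|^2)u_s\rangle
\le(E-E')\|u_s\|^2,
$$
where $E'$ is the ground state energy for the potential $V-Y_t$. The variational
principle gives $E-E'\le\int Y_tn_{V-Y_t}$. This bounds the norm of
$e^Fe^{-(H-E)}$. The left side of \eqref{eq:exp} is the expectation in $\Psi$ of
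a product of such operators and of contractions, so the claim follows.

For integer points put $\Sigma(z,t)=\sum_je^{-|X_j(t)-z|}$. Given a finite set
$A$ of such points, take $\varphi_t=a\sum_{z:(z,t)\in A}e^{-|\cdot-z|}$ and
$Y_t=2\varphi_t$. For some $a_0>0$, Lemma \ref{lem:density} gives
\begin{equation}\label{eq:Sigma}
\bE\exp\Big(a\sum_A\Sigma\Big)\le e^{C_1a\rho|A|},\qquad0<a\le a_0 .
\end{equation}
Hence $\{\Sigma>2C_1\rho\}$ is sparse.

Next suppose that points of $A$ with equal times are more than $2R+2$ apart. Let
$\chi(x)=\min(1,(R+1-|x|)_+)$ and $a=\min(\kappa,\frac18)$. Take
$\varphi_t=-a\sum_{z:(z,t)\in A}\chi(\cdot-z)^2$ and $Y_t=\varphi_t/2$. The right
side of \eqref{eq:exp} is then at most $e^{-c\rho|A|}$. By Markov's inequality
there is $c_2>0$ such that, outside a sparse set of points $(z,t)$, at least
$c_2\rho$ of the $X_j(t)$ are within distance $R+1$ of $z$.

\medskip\noindent
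{\bf Fast lines.} We use the decomposition of Lyons and Zheng \cite{LZ}. Write
the equation for $X$ and for its time reversal, and subtract. The drift cancels,
so an increment of the lifted path $X_j$ is the mean of a forward and a backward
Brownian increment. Thus the oscillation of $X_j$ on $[t,t+4]$ is at most
$\max(O_j,\widehat O_j)$. Here $O_j$ is the oscillation of $\sqrt2B_j$ on this
interval, and $\widehat O_j$ is its backward counterpart.

Fix a large $D$, and let $\Gamma(z,t)$ count the labels $j$ with
$$O_j\ge\max\big(D,\tfrac12|X_j(t)-z|\big).$$
Define $\widehat\Gamma$ in the same way from $\widehat O_j$ and $X_j(t+4)$. A
line that comes within distance $D$ of $z$ during $[t,t+4]$, and oscillates by at
least $D$, is counted by $\Gamma$ or by $\widehat\Gamma$.

The $O_j$ are independent of each other and of the past up to time $t$. Each
label is counted for at most $4O_j+1$ values of $z$, and for these values
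$1\le e^{2O_j-|X_j(t)-z|}$. Therefore, for any set $A_t$ of integer positions,
$$
\bE\Big[\exp\sum_{z\in A_t}\Gamma(z,t)\,\Big|\,\text{past}\Big]
\le\exp\Big(a_D\sum_{z\in A_t}\Sigma(z,t)\Big),
\qquad a_D=\bE\big[e^{6O_1+1};O_1\ge D\big].
$$
Note that $a_D\to0$ as $D\to\infty$. If the times in $A$ are congruent modulo
$4$, successive conditioning gives $\bE\exp\sum_A(\Gamma-a_D\Sigma)\le1$. By
Cauchy--Schwarz and \eqref{eq:Sigma},
$$\bE\exp\Big(\tfrac12\sum_A\Gamma\Big)\le e^{C_1a_D\rho|A|/2}.$$
So $\{\Gamma>2C_1a_D\rho\}$ is sparse, and by reversibility the same holds for
$\widehat\Gamma$.

Choose $D\ge R+5$ with $a_D\le a_0$ and $4C_1a_D\le c_2/2$, and use this estimate
with both $D$ and $3D$. At most $e^{6D}\Sigma$ lines start within distance $6D$
of $z$. Outside a sparse set of points $(z,t)$ we thus have, during $[t,t+4]$:
\begin{equation}\label{eq:counts}
\begin{gathered}
\text{at least $c_2\rho/2$ lines stay within distance $2D$ of $z$,}\\
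\text{at most $C_*\rho$ lines come within distance $3D$ of $z$.}
\end{gathered}
\end{equation}

\medskip\noindent
{\bf Pieces of a given type.} Let $A$ be a set of edges whose times $t_e$ are
congruent modulo $4$, and in which edges with equal $t_e$ are more than $7D$
apart. Let $\mathcal G$ be the event that \eqref{eq:counts} holds at
$(z_e,t_e-1)$ for every $e\in A$.

Condition on $X$ at the endpoints of the windows $[t_e-1,t_e+3]$. If $\mathcal G$
is still possible, these positions allow us to choose, for each $e$, a set of
$n_1=\lfloor c_2\rho/2\rfloor$ segments of lines over its window with both ends
within distance $2D$ of $z_e$. Call a chosen segment \emph{useful} if it stays
within distance $2D+1$ of $z_e$ and contains a piece of type $e$. A free bridge
is useful with probability at least $c$.

Let $\mathcal I$ be the set of useful segments, and let $I_0,I$ be disjoint sets
of chosen segments. Deleting the segments in $I$ decreases $\cA$. Replace them by
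independent bridges conditioned to be useful. On $\mathcal G$ each new segment
interacts with $O(\rho)$ others, so by \eqref{eq:loctime} the mean increase of
$\cA$ is at most $C|I|$. Jensen's inequality in \eqref{eq:FK} gives
$$
\bP(\mathcal I=I_0\cup I)\ge c_3^{|I|}\,\bP(\mathcal G,\ \mathcal I=I_0).
$$
Summing over $I$, we find
$\bP(\mathcal G,\mathcal I=I_0)\le(1+c_3)^{-(n_1|A|-|I_0|)}$. For small $c_4>0$,
the sum of this bound over all $I_0$ with $|I_0|\le c_4n_1|A|$ is at most
$e^{-c\rho|A|}$. Hence the edges that satisfy \eqref{eq:counts} and have fewer
than $c_4n_1$ pieces of their type form a sparse set.
\end{proof}

\section{Reconnection of world lines}\label{sec:reconnect}

In this section we extract a current model from the ground state. Put
$\beta=T+5$.

\begin{lemma}\label{lem:embed}
Given $\eps_0>0$, there is $\delta\in(0,1)$ such that the following holds for
$K=\delta\sqrt\rho$ and all large $\rho$, uniformly in $L$ and $T$. The process
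$X$ can be coupled with a current model whose frozen set is $\eps_0$-sparse, in
such a way that:
\begin{enumerate}
\item[(a)] If $(x,0)$ lies in the cell of the even vertex $u$, and $(y,0)$ lies
in the cell of the odd vertex $v$, then
$$M(u,v)\le C\rho^{-2}\gamma(x,y),\qquad M(v,u)\le C\rho .$$
\item[(b)] Let $\mathcal W=L^{-1}\sum_j\int_{-\beta}^\beta dX_j$. Then
$\mathcal W-\wind k$ and the unordered positions $X(\pm\beta)$ are functions of
the background.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Cutting and gluing.} A \emph{strand} is a path defined on
$[a,b]\subset[-\beta,\beta]$, where $a<b$ are integers. Its final point is a
\emph{head} if $b<\beta$, and its initial point is a \emph{tail} if $a>-\beta$.
Let $\mathfrak m$ be the sum over these intervals of the Wiener measures with
Lebesgue initial distribution. On finite sets of strands we use the measure
$d\eta=\sum_n\mathfrak m^{\otimes n}/n!$. If $\eta$ has $N$ points at each of the
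times $\pm\beta$, put
$$
F(\eta)=N!\,e^{2\beta E}\,\Psi(\eta(-\beta))\,\Psi(\eta(\beta))\,e^{-\cA(\eta)} .
$$
On configurations $\Omega$ without heads and tails, $F(\Omega)d\Omega$ is the law
of the unlabelled lines. Call $\Omega$ \emph{open} if it consists of $N-1$
complete lines, a strand on $[-\beta,0]$ ending at $y$, and a strand on
$[0,\beta]$ starting at $x$. Since $e^{-\beta(H-E)}\Psi=\Psi$, the open
configurations have mass $\gamma(x,y)\,dx\,dy$.

Two pieces \emph{touch} if they lie on the same strand and their closed time
intervals intersect. Remove from $\Omega$ a labelled family of pieces that do not
touch one another and contain no end of a strand. This leaves a set $\eta$ of
strands. By the Markov property,
\begin{equation}\label{eq:cut}
d\Omega\sum_{\text{families}}
\;=\;d\eta\sum_{\text{assignments}}\ \prod_i\mathbb W_{x_i,y_i}(d\omega_i).
\end{equation}
Here an assignment gives to each label $i$, injectively, a head $x_i$ and a later
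tail $y_i$ of $\eta$, and $\mathbb W_{x,y}$ is the unnormalized bridge measure.
For one piece, \eqref{eq:cut} is the factorization of $\mathfrak m$ into two
strands and a bridge. The general case follows by iteration.

For $x,y$ in the two cells of an edge $e$, and any set of paths $\eta$, define
$$
Z_\eta(x,y)=\int_{\text{type }e}e^{-\cA(\eta\cup\omega)+\cA(\eta)}\,
\mathbb W_{x,y}(d\omega).
$$
Let $Q_\eta^{x,y}(d\omega)$ be the corresponding probability measure. We write
$Z_\eta(\omega)$ when $x,y$ are the endpoints of $\omega$, and we put
$$
S_e(\eta)=\sum_{\text{pieces $\omega$ of type $e$ in $\eta$}}Z_\eta(\omega)^{-1}.
$$
Suppose that $O(\rho)$ paths of $\eta$ meet $B_e$, and that $\eta'$ is obtained
by adding paths, $n$ of which meet $B_e$. Then
\begin{equation}\label{eq:Z}
c\le Z_\eta\le C,\qquad0\le\log(Z_\eta/Z_{\eta'})\le Cn/\rho .
\end{equation}
The first estimate follows from Jensen's inequality and \eqref{eq:loctime}. It
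shows that $Q_\eta^{x,y}$ has a bounded density with respect to the free bridge.
Jensen's inequality under $Q_\eta^{x,y}$ then gives the second.

\medskip\noindent
{\bf Selection of pieces.} Sample $(\zeta,U)$ from $\bP_0$, independently of
$\Omega$. The edge $e\in\cE$ receives $k_e\in[K-2,3K+1]$ labelled \emph{slots}.
For each slot draw, independently, a piece $\omega$ of type $e$ in $\Omega$ with
probability $1/(Z_\Omega(\omega)S_e(\Omega))$. If there is no such piece, call
$e$ \emph{empty}.

Remove every drawn piece that does not touch the piece in any other slot, and let
$\eta$ be what remains. The other drawn pieces stay in $\eta$ and are marked with
their slots. An edge is \emph{marked} if it is empty or has a marked piece. The
\emph{marks} record the marked pieces, the empty edges, and the values of $k$ on
marked edges. The only restrictions on the marked pieces are that each touches
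another and that none contains a head or a tail. These restrictions do not depend
on how $\eta$ is glued together.

Colour the edges with a bounded number of colours, so that distinct edges within
distance $10$ have different colours. Order the removed pieces by colour, then by
edge, then by slot. Let $\eta_i$ consist of $\eta$ and the pieces before
$\omega_i$. By \eqref{eq:cut}, the joint law of all variables is
\begin{equation}\label{eq:joint}
\bP_0(d\zeta,dU)\,F(\eta)\,d\eta\sum_{\text{marks}}\ \sum_{\text{assignments}}\
\prod_iQ_{\eta_i}^{x_i,y_i}(d\omega_i)\prod_{e\in\cE}\Theta_e .
\end{equation}
Here $\Theta_e=\1(S_e(\Omega)=0)$ for an empty edge, and otherwise
$$
\Theta_e=\prod_{\omega_i\text{ removed for }e}Z_{\eta_i}(\omega_i)
\prod_{\omega\text{ drawn for }e}\frac1{Z_\Omega(\omega)S_e(\Omega)} .
$$
Given $\eta$ and the marks, $\Theta_e$ depends only on the removed pieces of
edges within distance $10$ of $e$.

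Let $n_u$ be the number of heads in the cell of $u$ if $u$ is even, and the
number of tails if $u$ is odd. An assignment in \eqref{eq:joint} is a bijection,
at every vertex, between these $n_u$ points and the slots of removed pieces.
Assignments therefore exist exactly when $\dv k=\sigma$, for a function $\sigma$
determined by $\eta$ and the marks. Their number is then $\prod_un_u!$.

\medskip\noindent
{\bf Good and frozen edges.} Call $e$ \emph{regular} if it is unmarked, at most
$3C_*\rho$ strands of $\eta$ meet $B_e$, and $\eta$ contains at least $c_*\rho/2$
pieces of type $e$. This depends only on $\eta$ and the marks.

Only $O(K)$ removed pieces meet $B_e$, and each overlaps at most one piece of
type $e$ in $\Omega$. For a regular edge, \eqref{eq:Z} thus gives
$S_e(\eta)\ge c\rho$ and $S_e(\Omega)=S_e(\eta)(1+O(K/\rho))$. Hence, for every
$k$, every assignment and all bridges,
\begin{equation}\label{eq:flat}
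\big|\log\Theta_e+k_e\log S_e(\eta)\big|\le C_0K^2/\rho=C_0\delta^2 .
\end{equation}
Declare each regular edge \emph{good}, independently, with probability
$$
e^{-C_0\delta^2}S_e(\eta)^{-k_e}/\Theta_e\in[e^{-2C_0\delta^2},1].
$$
All other edges are \emph{bad}. In \eqref{eq:joint}, the factor of a good edge
becomes exactly $e^{-C_0\delta^2}S_e(\eta)^{-k_e}$. The factor of a bad edge is
non-negative and has the same locality as $\Theta_e$.

The kernel $Q_{\eta_i}$ involves only earlier pieces of the same edge and pieces
of earlier colours within distance $10$. Since the number of colours is bounded,
there is a constant $D_1$ with the following property. Under the product of the
kernels, the joint law of the pieces within distance $10$ of the bad edges
depends only on the part of the assignment within distance $D_1$ of them. We
freeze all edges within distance $D_1$ of a bad edge.

The background $\fb$ consists of $\eta$, the marks and the set of bad edges.
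Choose an assignment uniformly at random. Its restriction to the frozen slots is
a uniform injection at each vertex, whose law depends on $k$ only through the
frozen edges. Let $G(k)$ be the resulting expectation of the product of the bad
factors, multiplied by the indicator that $k$ has the recorded values on marked
edges. Put $\vartheta_e=-\log S_e(\eta)$ on good edges and $\vartheta_e=0$ on bad
ones. Finally, let $\nu$ be
$$e^{-C_0\delta^2\#\{\text{good edges}\}}\prod_un_u!\ F(\eta)\,d\eta$$
times counting measure on marks and bad sets. Then the law of $(\fb,\zeta,U)$ is
\eqref{eq:model}, and its $(\zeta,U)$-marginal is $\bP_0$ by construction.

\medskip\noindent
{\bf Sparseness.} A line gives rise to at most three strands meeting $B_e$, and
$K\ll\rho$. So a typical unmarked edge is regular. On a typical edge, any given
piece is drawn in a given slot with probability at most $C/\rho$, and only $O(K)$
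pieces of its type touch the pieces in other slots. Given $(\Omega,k)$, such an
edge is therefore marked with probability at most $CK^2/\rho=C\delta^2$. These
events are conditionally independent for edges more than $20$ apart. A regular
edge is declared bad with probability at most $2C_0\delta^2$. Together with Lemma
\ref{lem:typical}, this makes the frozen set $\eps_0$-sparse for small $\delta$
and large $\rho$.

\medskip\noindent
{\bf Proof of (a).} We apply the same random procedure to open configurations.
The estimate \eqref{eq:flat} remains valid. We count only outcomes in which no
edge at $u$ or $v$ is frozen, so that the function $G$ is unchanged.

First let a strand start at $(x,0)$ and another end at $(y,0)$. The total mass is
$\gamma(x,y)$. Consider the outcomes in which a piece starting at $(x,0)$ and a
piece ending at $(y,0)$ are both removed. Formula \eqref{eq:cut} then holds with
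$(x,0)$ as an additional head and $(y,0)$ as an additional tail. The constraint
becomes $\dv k=\sigma+\delta_u-\delta_v$, and the number of assignments is
multiplied by $(n_u+1)(n_v+1)\ge K^2$. These outcomes thus have mass at least
$K^2M(u,v)$.

On the other hand, the two pieces are distinct, and both must be drawn on regular
edges. Regularity implies $S_e(\Omega)\ge c\rho$ and $Z_\Omega\ge c$. Given
$(\Omega,k)$, such a pair of draws has probability at most $(CK/\rho)^2$. Hence
$K^2M(u,v)\le CK^2\rho^{-2}\gamma(x,y)$.

Next let a strand end anywhere in the cell of $u$, and another start anywhere in
the cell of $v$. The total mass is the integral of $\gamma$ over the two cells.
It is at most $C\rho$, by Cauchy--Schwarz and Lemma \ref{lem:density}. Consider
the outcomes in which no drawn piece contains either of the two ends. One head at
$u$ and one tail at $v$ are then left unassigned. The constraint becomes
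$\dv k=\sigma-\delta_u+\delta_v$, and the number of assignments is the same as in
\eqref{eq:joint}. These outcomes have mass $M(v,u)$, so $M(v,u)\le C\rho$.

\medskip\noindent
{\bf Proof of (b).} The displacement of a removed piece of type $e$ is
$\epsilon_e$, plus the offset of its tail from the centre of its cell, minus the
corresponding offset of its head. The sum of all offsets, the displacements of
the strands and the positions at times $\pm\beta$ are determined by $\eta$. The
difference between $k_e$ and the number of pieces removed for $e$ is determined
by the marks.
\end{proof}

\section{Multiscale rounding}\label{sec:round}

In this section and the next we consider an arbitrary current model with an
$\eps_0$-sparse frozen set. In geometric statements, the edges outside $\cE$
count as frozen. We choose first a large integer $J$, then a large length
$\ell_0$, and finally $\eps_0$ small and $K,L$ large.

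Let $m_e=\dist(\zeta_e,\{K,3K\})$ and $\pi_e(s)=p(s)e^{\vartheta_es}$. For a flow
$\tau$ define
$$
\cR(\tau)=\prod_e\frac{\pi_e(\zeta_e+\tau_e)}{\pi_e(\zeta_e)},\qquad
\mathcal L(\tau)=\sum_e\tau_e(\log\pi_e)'(\zeta_e),\qquad
\|\tau\|_\zeta^2=4q\sum_e\frac{\tau_e^2}{m_e^2}.
$$
If $|\tau_e|\le m_e/2$ for all $e$, and in particular if $\|\tau\|_\zeta\le1$,
Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\log\cR(\tau)-\mathcal L(\tau)|\le\|\tau\|_\zeta^2 .
\end{equation}
Under $\bP$ the $m_e$ are independent, and $\bP(m_e\le sK)\le Cs^{401}$. Thus
$K^2/m_e^2$ has a bounded moment of order $200$. For any fixed set of $n$ edges,
the Marcinkiewicz--Zygmund inequality yields
\begin{equation}\label{eq:MZ}
\bP\Big(\sum_eK^2/m_e^2>Cn\Big)\le Cn^{-100}.
\end{equation}

Put $c_f=\langle\vartheta,\d\delta_f\rangle$, and let $\{\xi\}$ be the fractional
part of $\xi$. By \eqref{eq:k},
\begin{equation}\label{eq:tilt}
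\langle\vartheta,k\rangle=\langle\vartheta,\zeta\rangle+\sum_fc_fU_f
-\langle\vartheta,\{\xi\}\rangle .
\end{equation}
Declare each inner face without frozen edges \emph{free}, independently, with
probability $e^{-|c_f|-c_fU_f}$. This cancels the factor $e^{c_fU_f}$ in the
weight. All other faces are \emph{pinned}.

\begin{lemma}\label{lem:pinned}
The set of pinned inner faces is $\ell_0^{-24}$-sparse.
\end{lemma}

\begin{proof}
We cover this set by four sets, each of which is $\eps$-sparse with $\eps\to0$ as
$\eps_0\to0$ and $K\to\infty$. The first consists of the faces with a frozen
edge, and the second of the faces with an edge where $m_e\le\sqrt K$. Put
$n=\lfloor K^{1/4}\rfloor$. The third consists of the other pinned faces with
$|c_f|\le n^{-1/2}$. Each such face is pinned with conditional probability at
most $2n^{-1/2}$.

The fourth set consists of the faces outside the first two with
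$|c_f|>n^{-1/2}$. Let $A$ be a set of pairwise non-adjacent inner faces. Fix a
background in which none of them has a frozen edge. The integer flow
$\tau=n\sum_{f\in A}{\rm sign}(c_f)\,\d\delta_f$ has zero divergence and vanishes
on frozen edges. By \eqref{eq:tilt}, adding it to $\zeta$ multiplies the density
by $\cR(\tau)$, so $\bE[\cR(\tau)|\fb]\le1$. If $A$ lies in the fourth set and
$K$ is large, then $\cR(\tau)\ge(e^{\sqrt n}/2)^{|A|}$. Markov's inequality
finishes the proof.
\end{proof}

\noindent
{\bf Attempts.} Let $a$ be a function on faces such that $\d a$ is a non-zero
flow. Decompose orthogonally $\zeta=\zeta^\perp+s\,\d a$, and put
$$
\Pi(s)=\prod_{e\in\operatorname{supp}\d a}\pi_e\big(\zeta^\perp_e+s(\d a)_e\big).
$$
Let $I$ be the interval of the form $[2n,2n+2)$, $n\in\bZ$, that contains $s$. An
\emph{attempt} with $a$ is a coin toss that succeeds with probability
$\inf_I\Pi/\Pi(s)$. After a success, the factor $\Pi(s)$ in the density is
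replaced by $\inf_I\Pi$, which does not change when $s$ moves within $I$. A
failure is called \emph{rough} if $\|\d a\|_\zeta>1/J$, and \emph{smooth}
otherwise. The \emph{support} of the attempt is the support of $\d a$.

\medskip\noindent
{\bf Islands.} Put $\ell_{j+1}=\ell_j^{3/2}$, and let $j_*$ be the largest $j$
with $\ell_j\le\sqrt L$. Thus $\ell_{j_*}>L^{1/3}$. Starting from the set $\cD_0$
of pinned faces, we construct sets $\cD_0\supset\dots\supset\cD_{j_*}$.

Let $j<j_*$. A point $z\in\cD_j$ is \emph{isolated} if no point of $\cD_j$ has
distance in $(\ell_j,\ell_{j+1}/20]$ from $z$. Its \emph{island} is
$\cD_j\cap B(z,\ell_j)$, where balls are closed. Two isolated points either have
the same island or are more than $\ell_{j+1}/20$ apart. Choose, by a fixed rule,
one isolated point $z$ of each island as its centre. We call
$B(z,\ell_j^{5/4})$ a \emph{zone} of level $j$. An edge lies in a zone if both
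adjacent faces do.

Define a map $\phi_j$ of the cylinder as follows. Around each centre $z$ it is
radial, collapses $B(z,2\ell_j^{5/4})$ to $z$, and is affine in the radius from
there up to the radius $\ell_{j+1}/40$, where it becomes the identity. Elsewhere
it is the identity. Its Lipschitz constant is at most $1+C\ell_j^{-1/4}$, and it
moves points by at most $2\ell_j^{5/4}$. For large $\ell_0$, the composition
$$\Phi_j=\phi_{j-1}\circ\dots\circ\phi_0,\qquad\Phi_0={\rm id},$$
is therefore $2$-Lipschitz and moves points by at most $\ell_j/100$. It is
constant on every zone of level $i<j$, because $\Phi_i$ maps that zone into the
ball collapsed by $\phi_i$.

Let $\alpha(s)=\min(1,(2-s)_+)$. For an island of level $j$ with centre $z$,
consider the functions
$$
a(f)=\alpha\big(|\Phi_j(f)-z|/r\big),\qquad
r=2\ell_j,\ 20\ell_j,\ 200\ell_j,\dots,\qquad r\le\ell_j^{5/4}/4 .
$$
There are at least $(\log\ell_j)/20$ of them. We make attempts with these
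functions in turn, and stop at the first success. If there is a success, the
island is \emph{removed}. The islands are treated in a fixed order, and
$\cD_{j+1}$ is what remains of $\cD_j$.

Each such $a$ equals $1$ on its island, vanishes on the rest of $\cD_j$, and is
constant on every zone of lower level. Moreover $|\d a|\le2/r$, and $\d a$ is
supported at distances between $r/2$ and $3r$ from $z$, inside the zone. Hence
all attempts have disjoint supports. The two faces of a frozen edge are adjacent
points of $\cD_0$, so they always belong to the same islands. Thus $\d a$
vanishes on frozen edges. Faces that are not inner never belong to an island.

\medskip\noindent
{\bf Histories.} A \emph{history} $\fh$ consists of $\fb$, $\cD_0$ and the
outcomes of the attempts made so far, including the kind of each failure. It
determines the next attempt. We run the same procedure when $\sigma$ is replaced
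by $\sigma+\sigma'$. By \eqref{eq:tilt}, the weight of $\fh$ and $(\zeta,U)$ has
a Lebesgue density of the form
\begin{equation}\label{eq:density}
\Xi_\fh\big(\{\xi\},\xi|_{\rm frozen},U|_{\cD_0}\big)\,\1(\dv k=\sigma+\sigma')
\prod_e\pi_e(\zeta_e)\prod_{\text{attempts}}P_a(\zeta).
\end{equation}
Here $P_a$ is the probability of the recorded outcome. It depends only on $\zeta$
on the support of the attempt. Let $\mathcal Z_\fh(\sigma')$ be the integral of
\eqref{eq:density} over $(\zeta,U)$.

\begin{lemma}[Rounding]\label{lem:round}
Let $\fh$ be a history in which all levels below $j$ are complete. Let $\tau$ be
a flow that vanishes on frozen edges and in all zones of level below $j$. Suppose
that $\tau\equiv\d\psi$ modulo $1$, where $\psi$ is an $\R/\bZ$-valued function
that is constant on each of these zones and vanishes on $\cD_j$. Then there is a
bijection of the variables $(\zeta,U)$, preserving Lebesgue measure, such that:
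\begin{enumerate}
\item[(i)] it adds $\tau$ to $\zeta$, and otherwise moves only the $U_f$ of free
faces and the coordinates $s$ of successful attempts of level below $j$, each
within its interval $I$;
\item[(ii)] it changes $\xi$ by an integer flow $\tau+\d\chi$ that vanishes on
frozen edges, where $\chi$ is supported on inner faces.
\end{enumerate}
If $\tau$ vanishes on the supports of all attempts in $\fh$, it follows that
\begin{equation}\label{eq:move}
\mathcal Z_\fh(\dv\tau)\ge\mathcal Z_\fh(0)\,\bE[\cR(\tau)\,|\,\fh].
\end{equation}
\end{lemma}

\begin{proof}
Add $\tau$ to $\zeta$, and start with $\chi=0$. Go through the islands removed at
levels $j-1,\dots,0$, in this order. When an island is reached, $\psi+\chi$ is
constant on it. Let $a$ be its successful function. Rotate the coordinate $s$
within $I$, viewed as a circle of length $2$, by the number in $[0,1)$ that is
congruent to $-(\psi+\chi)$ on the island. If $s'-s$ is the actual increment, add
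$(s'-s)a$ to $\chi$. Now $\psi+\chi\equiv0$ on this island. Nothing has changed
on $\cD_j$ or on the islands treated before, since $a$ vanishes there.

At the end, $\psi+\chi\equiv0$ on all of $\cD_0$. At every free face rotate $U_f$
within $[0,1)$ by $-(\psi+\chi)(f)$, and add the increment to $\chi(f)$. Then
$\psi+\chi\equiv0$ everywhere, and $\xi$ has changed by
$\tau+\d\chi\equiv\d(\psi+\chi)\equiv0$. On a frozen edge, neither $\zeta_e$ nor
the adjacent $U_f$ have moved. The supports of the attempts are disjoint, and
each coordinate was rotated by an amount that depends only on coordinates treated
before it. The map is therefore a measure-preserving bijection.

The map preserves the first factor of \eqref{eq:density} and the factors
$\inf_I\Pi$ of the attempts it uses. It changes $\dv k$ by $\dv\tau$. If $\tau$
avoids the supports of all attempts, the remaining factors are multiplied by
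$\cR(\tau)$. Integrating over the set where the original density is positive
gives \eqref{eq:move}.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\fh$ be as in Lemma \ref{lem:round}. Let $a$ be determined by $\fh$,
integer-valued on $\cD_j$, and constant on each zone of level below $j$. Suppose
that $\d a$ vanishes on frozen edges and on the supports of all earlier attempts.
Then, given $\fh$, the attempt with $a$ is a smooth failure with probability at
most $e^{-1200}$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:move} with $\psi=\pm Ja$, we get
$\bE[\cR(\pm J\d a)|\fh]\le1$. Suppose that $\|\d a\|_\zeta\le1/J$. If
$|\mathcal L(\d a)|\le J^{-1/2}$, then by \eqref{eq:taylor} the coin fails with
probability at most $2J^{-1/2}+4J^{-2}$. Otherwise \eqref{eq:taylor} shows that
one of the ratios $\cR(\pm J\d a)$ is at least $e^{\sqrt J-1}$. This has
conditional probability at most $2e^{1-\sqrt J}$. It remains to choose $J$ large.
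\end{proof}

\begin{lemma}[Survival of pinned faces]\label{lem:survive}
Let $j\le j_*$, and let $z_1,\dots,z_n$ be faces with times in $[-T/2,T/2]$ and
mutual distances larger than $\ell_j$. Then
$$\bP(z_1,\dots,z_n\in\cD_j)\le\ell_j^{-8n}.$$
\end{lemma}

\begin{proof}
If $z\in\cD_{i+1}$, there are two possibilities. Either $z$ is isolated at level
$i$ and all attempts for its island fail, or $\cD_i$ contains both $z$ and a
point $z'$ with $\ell_i<|z-z'|\le\ell_{i+1}/20$. Repeating this alternative
produces a binary tree that witnesses the event $z\in\cD_j$. Its leaves are of
three kinds:
\begin{enumerate}
\item a pinned inner face;
\item an isolated point of level $i$ whose island has a rough failure;
\item an isolated point of level $i$ whose island has only smooth failures.
\end{enumerate}
Surround each leaf of the second or third kind by a ball of radius
$2\ell_i^{5/4}$. By induction, the tree and these balls lie in
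$B(z,\ell_j/10)$. Hence the leaves in the trees of $z_1,\dots,z_n$ are distinct,
and their balls are disjoint.

Fix the trees and the kinds of their leaves. We estimate the three kinds
separately. By Lemma \ref{lem:pinned}, leaves of the first kind cost a factor
$\ell_0^{-24}$ each. A leaf of the second kind at $z$ implies
$$\sum_{e\in B(z,4r)}\frac{K^2}{m_e^2}>\frac{K^2r^2}{16qJ^2}$$
for one of the radii $r$ of level $i$. For large $K$ and $\ell_0$, this has
probability at most $\ell_i^{-60}$ by \eqref{eq:MZ}. These events involve
disjoint sets of edges, so they are independent. Leaves of the third kind refer
to distinct attempts, each of which is identified by the preceding history. By
Lemma \ref{lem:smooth} and successive conditioning, each such leaf costs a factor
$e^{-1200(\log\ell_i)/20}=\ell_i^{-60}$.

By H\"older's inequality, the joint probability is at most the product of the
cube roots of all these factors. Let $\mathfrak w_i$ bound the sum of such
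products over all trees witnessing $z\in\cD_i$ for a given $z$. We may take
$$
\mathfrak w_0=\ell_0^{-8},\qquad
\mathfrak w_{i+1}=2\ell_i^{-20}+\ell_{i+1}^2\mathfrak w_i^2 .
$$
If $\mathfrak w_i\le\ell_i^{-8}$, then
$\mathfrak w_{i+1}\le2\ell_i^{-20}+\ell_i^{-13}\le\ell_i^{-12}=\ell_{i+1}^{-8}$.
The lemma follows by induction.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:thm3}

\begin{proof}
Complete all levels below $j_*$, and write $\Phi=\Phi_{j_*}$.

\medskip\noindent
{\bf Part (a).} Put $r=|u-v|$. There is a smooth $\R/\bZ$-valued function
$\psi_0$ on the cylinder punctured at $u$ and $v$ that winds once around each of
them, in opposite directions, vanishes outside $B(u,3r)$, and satisfies
$$|\nabla\psi_0(z)|\le C|z-u|^{-1}+C|z-v|^{-1}.$$
To construct it, lift $u,v$ to points of the complex plane at distance $r$.
Multiply the principal branch of $\frac1{2\pi}\arg\frac{z-u}{z-v}$ by a cutoff
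that equals $1$ on $B(u,2r)$, and periodize.

Let $\mathcal G$ be the event that $\cD_j$ has no point within distance
$\ell_{j+1}$ of $u$ or $v$ for any $j<j_*$, and that $\cD_{j_*}$ has no point
with time in $[-10L,10L]$. It is determined by the history. By Lemma
\ref{lem:survive},
$$
\bP(\mathcal G^c)\le C\sum_j\ell_j^{3-8}+CL^{2-8/3}\le\tfrac1{10}.
$$
On $\mathcal G$ no edge at $u$ or $v$ is frozen, and $\Phi$ is the identity near
both points. Moreover $\phi_j$ moves any $z$ by at most
$4\ell_j^{-1/4}\dist(z,\{u,v\})$, so $\Phi$ moves it by at most
$\frac1{10}\dist(z,\{u,v\})$. Thus $\psi=\psi_0\circ\Phi$ is continuous away from
$u$ and $v$, has the same windings as $\psi_0$, and vanishes outside $B(u,4r)$.

Let $\tau_e$ be the increment of a continuous lift of $\psi$ along the segment
from the face to the right of $e$ to the face on its left. Then
$\tau\equiv\d\psi$. The divergence of $\tau$ at a vertex is the winding of $\psi$
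around it, so with the appropriate sign of $\psi_0$ we have
$\dv\tau=\delta_u-\delta_v$. The function $\psi$ is constant on every zone and
vanishes near $\cD_{j_*}$. Every frozen edge either lies in a zone or has both
faces in $\cD_{j_*}$. Hence \eqref{eq:move} applies to $\tau$ and to $-\tau$.
Integrating over the histories in $\mathcal G$ and using Cauchy--Schwarz, we
obtain
\begin{equation}\label{eq:CS}
M(u,v)M(v,u)\ge\bE[\1_{\mathcal G}\cR(\tau)]\;\bE[\1_{\mathcal G}\cR(-\tau)]
\ge\Big(\bE\big[\1_{\mathcal G}\sqrt{\cR(\tau)\cR(-\tau)}\,\big]\Big)^2 .
\end{equation}

The flow $\tau$ is random, but it obeys the deterministic bound
$$
|\tau_e|\le\bar\tau_e:=C\big(|e-u|^{-1}+|e-v|^{-1}\big)\1(|e-u|\le4r+1).
$$
The probability that $\bar\tau_e>m_e/2$ for some $e$ is at most
$C\sum_e(\bar\tau_e/K)^3\le\frac1{10}$. Also
$\bE\|\bar\tau\|_\zeta^2\le CK^{-2}\log(2+r)$. By Markov's inequality and
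\eqref{eq:taylor}, in which the linear terms for $\pm\tau$ cancel, with
probability at least $\frac12$ the event $\mathcal G$ occurs and
$$
\cR(\tau)\cR(-\tau)\ge e^{-2\|\bar\tau\|_\zeta^2}\ge(2+r)^{-C/K^2}.
$$
Inserting this in \eqref{eq:CS} proves (a).

\medskip\noindent
{\bf Part (b).} Let $b=AL/K^2$, where $A$ is a large constant depending on $J$.
For large $K$ we have $\sqrt L\le b\le L$. Choose $n\ge T/(8b)$ consecutive
strips $\Lambda\times[t_i,t_i+4b)$ with times in $[-T/2,T/2]$. For each strip
that does not meet $\cD_{j_*}$, make one further attempt, with
$$
a_i(f)=\alpha\Big(\frac{{\rm time}(\Phi(f))-t_i}b\Big).
$$
The flow $\d a_i$ is supported in the strip and satisfies $|\d a_i|\le2/b$. The
hypotheses of Lemma \ref{lem:smooth} hold with $j=j_*$. Since $a_i$ equals $1$
below the strip and $0$ above it, $\wind\d a_i=\pm1$, with the same sign for all
$i$.

A strip can be without a success for three reasons. It may meet $\cD_{j_*}$. For
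pairwise non-adjacent strips, this costs a factor $CL^{-2/3}$ each, by Lemma
\ref{lem:survive}. It may have a rough failure. Then the sum of $K^2/m_e^2$ over
its $O(Lb)$ edges exceeds $ALb/(16qJ^2)$. These events are independent, and for
large $A$ each has probability at most $C/L$, by \eqref{eq:MZ}. Finally it may
have a smooth failure, which costs a factor $e^{-1200}$. The strips without a
success therefore form a $\frac1{100}$-sparse set. In particular, the number
$n_1$ of successes satisfies $\bP(n_1<n/2)\le2^n10^{-n}\le e^{-n}$.

Fix the final history $\fh$. Divide the space of $(\zeta,U)$ into $2^{n_1}$
parts, according to whether the coordinate $s$ of each successful strip lies in
the lower or the upper half of its interval $I$. For a set $S$ of successful
strips, apply Lemma \ref{lem:round} with $\psi=\sum_{i\in S}a_i$ and
$\tau=\sum_{i\in S}\d a_i$. The resulting bijection maps the part in which all
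these coordinates are in the lower half onto the part in which exactly those of
$S$ are in the upper half. On that part it preserves the density
\eqref{eq:density}, since each coordinate stays in its interval. It changes
$\wind k$ by $\pm|S|$. Summing over $S$ gives
$$
\big|\bE[e^{i\theta\wind k}\,|\,\fh]\big|
\le\Big|\frac{1+e^{i\theta}}2\Big|^{n_1}\le e^{-\theta^2n_1/8}.
$$
The expectation of the right side is at most
$e^{-\theta^2n/16}+e^{-n}\le2e^{-\theta^2n/16}$. Since $\fh$ contains $\fb$ and
$n\ge cK^2T/L$, this proves (b).
\end{proof}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Take $\eps_0$ from Theorem \ref{thm:3}, and take $K=\delta\sqrt\rho$ from Lemma
\ref{lem:embed}.

\medskip\noindent
{\bf Density matrix.} Given $x$ and $y$, let $u$ and $v$ be as in Lemma
\ref{lem:embed}(a). Their times are $0$ and $-\frac32$, and
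$|u-v|\le|x-y|+3$. Combining that lemma with Theorem \ref{thm:3}(a), we get
$$
\gamma(x,y)\ge c\rho^2M(u,v)\ge c\rho\,M(u,v)M(v,u)
\ge c\rho\,(5+|x-y|)^{-C/\rho}.
$$
This implies \eqref{eq:qlro}.

\medskip\noindent
{\bf Superfluid fraction.} The upper bound in \eqref{eq:stiff} follows by using
$\Psi$ as a trial state. For the lower bound, let $\Psi_\theta$ be a normalized
ground state of $H(\theta)$. The function $f=\Psi_\theta/\Psi$ is bounded and
symmetric. The twist multiplies the weight of a configuration of lines by
$e^{i\theta\mathcal W}$, so
$$
e^{-2\beta(E(\theta)-E)}
=\bE\Big[\overline{f(X(-\beta))}\,f(X(\beta))\,e^{i\theta\mathcal W}\Big].
$$
We condition on the background. Since $L\ge\rho^3\ge K^5$, Lemma
\ref{lem:embed}(b) and Theorem \ref{thm:3}(b) bound the right side by
$2\|f\|_\infty^2e^{-c\theta^2\rho T/L}$. Recalling that $\beta=T+5$ and letting
$T\to\infty$, we obtain \eqref{eq:stiff}.
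\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Part (ii) is Theorem \ref{thm:1} after the change of units leading to
\eqref{eq:LL}.

For (i) we place the whole twist in a weak link, following Leggett's variational
argument \cite{Leg}; compare \cite{AKPR,KMSY}. The derivations of \eqref{eq:mu}
and \eqref{eq:remove} apply directly to the interaction $g\delta$ and to any
bounded potential. By the law of large numbers,
$$0\le\mu_N\le V_0/2+g\varrho+o(1)\le V_0-3+o(1).$$
By the Borel--Cantelli lemma, almost surely for all large $L$ there is an
interval $I\subset\Lambda$ of length $\ell\ge0.99\log_2L$ on which $V=V_0$. Use
\eqref{eq:remove} with $\chi(x)=\exp(\frac32\dist(x,I^c))$. Since $h\ge0$, the
ground state density $n$ satisfies
$$
\Big(V_0-\mu_N-\frac94\Big)\int_I\chi^2n\le\mu_NN .
$$
If $I_0$ is the unit interval in the middle of $I$, it follows that
$\int_{I_0}n=O(Le^{-3\ell/2})=O(L^{-1.1})$. Let $\varphi$ be periodic with
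$\varphi'=\theta\1_{I_0}-\theta/L$. The trial state
$\Psi\exp(i\sum_j\varphi(x_j))$ and the diamagnetic inequality give
$$0\le E(\theta)-E(0)\le\theta^2\int_{I_0}n=o(1/L).$$
This proves (i).
\end{proof}

\end{document}
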